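# Schrijver's rainbow path problem and its directed version for all large degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all large $d$, every $d$-regular digraph properly edge-coloured with $d$ colours contains a rainbow path with $d-1$ edges. This is best possible. For large $d$ it answers a question of Schrijver and its directed generalisation, posed by Bucić, Frederickson, Müyesser, Pokrovskiy and Yepremyan. Thus the rearrangement property conjectured by Graham holds for large sets without any group structure. Consequences include Alspach's conjecture on partial sums for all large sets, and a new proof of Montgomery's theorem on transversals in Latin squares.

## 1. Introduction

Our digraphs have no loops and at most one edge from $u$ to $v$. Paths and cycles are directed. An edge-colouring is *proper* if edges with the same tail, or the same head, have different colours. A subdigraph is *rainbow* if its edges have distinct colours.

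A nonempty digraph, finite or infinite, is *Latin of degree $d$* if all its in- and out-degrees equal $d$ and it is properly coloured with $d$ colours. Examples are:

- $d$-regular graphs properly coloured with $d$ colours, with each edge replaced by two opposite edges;
- Cayley digraphs;
- Latin squares with constant diagonal.

Schrijver asked whether every graph of the first kind has a rainbow path with $d-1$ edges, and verified this for $d\le10$ (see [4]). Bucić, Frederickson, Müyesser, Pokrovskiy and Yepremyan [4] asked the same for all Latin digraphs. For Cayley digraphs of $\mathbb F_p$ this is Graham's 1971 rearrangement conjecture. For Cayley digraphs of general groups it is the central question of Bedert, Bucić, Kravitz, Montgomery and Müyesser [2].

**Theorem 1.** *There is $d_0$ such that every Latin digraph of degree $d\ge d_0$ contains a rainbow path with $d-1$ edges.*

The bound is sharp. In a Cayley digraph of an abelian group whose generators sum to zero, every rainbow walk with $d$ edges is closed.

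**Previous results.** The best general bound was $(1-o(1))d$. It was proved in [4] for graphs and dense digraphs, and by Wilson [14] for all digraphs. Exact results were known in two main settings.

- *Complete graphs.* Montgomery [11] proved that every Latin square of large order $n$ has a partial transversal with $n-1$ cells. Andersen's conjecture, that every properly coloured $K_n$ has a rainbow path with $n-2$ edges, was proved for large $n$ in [15].
- *Cayley digraphs.* The paper [2] treats large subsets of $\mathbb F_2^n$, and subsets of size at least $|G|^{1-c}$ in finite groups $G$. Pham and Sauermann [13], together with [2, 3, 12], settled Graham's conjecture for large primes. Large subsets of finite abelian groups were settled by Kuang and Wang [10] and in [16]. The recent preprint [17] addresses all finite groups.

**Corollary 2.** *The following hold for all large $d$ and $n$.*

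(a) *Any $d$ distinct non-identity elements of any group, finite or infinite, can be ordered so that their nonempty partial products are distinct.*

(b) *Any $d$ distinct nonzero elements of an abelian group can be ordered so that the partial sums $p_0=0,p_1,\dots,p_d$ are distinct, except that $p_d=p_0$ when the elements sum to zero.*

(c) *Every Latin square of order $n$ has a partial transversal with $n-1$ cells.*

We claim no novelty for finite groups in (a), and (c) is Montgomery's theorem. Part (b) is Alspach's conjecture (strong sequenceability, see [1, 4]) for large sets. Its conclusion is stronger than that of the main theorems of [10, 16], although [10] obtains it for sets containing a large dissociated subset.

We do not treat small $d$. Nor do we treat colourings with more than $d$ colours, which the results quoted from [4, 14, 15] allow.

Theorem 1 follows from two results with independent proofs. Call a digraph on $n$ vertices *$\varepsilon$-dense* if it is properly coloured with $n$ colours and all in-degrees, out-degrees and colour class sizes are at least $(1-\varepsilon)n$.

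**Theorem 3.** *Fix $\varepsilon>0$ and let $d$ be large. Every weakly connected Latin digraph of degree $d$ with more than $(1+\varepsilon)d$ vertices has a rainbow path with $d-1$ edges. If it is a Cayley digraph of an abelian group, it has a rainbow path or cycle with $d$ edges.*

**Theorem 4.** *Every sufficiently large $10^{-5}$-dense digraph has a rainbow Hamilton path.*

**Method.** For Theorem 3 we split the colours randomly in half and grow the path in both directions. Each direction sees a stream of random colours that remains unpredictable to its last step. A union bound combines the two directions.

For Theorem 4 we show, by counting, that a random almost-perfect rainbow matching answers adaptive queries as though its edges were being generated on demand. We then augment it by making two search trees meet.

Several ingredients have precedents:

- local repair of a random ordering [13];
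- using up leftover colours at the end of a path [2];
- martingale weights [8];
- entropy bounds for matchings [5, 6];
- switchings in a random matching [9];
- networks of switches [12];
- identically coloured cycles [7].

The only outside tools we use are basic entropy inequalities, Brouwer's theorem, and the Chernoff, Azuma and bounded differences inequalities. Implicit constants may depend on fixed parameters, but not on the digraph. We omit harmless rounding.

## 2. Proof of Theorem 3

Write $vc$ for the head of the edge of colour $c$ leaving $v$, and extend this notation to words. Each colour permutes the vertex set $V$, and $c\mapsto vc$ is injective. Therefore:

$(*)$ *If all letters of a word $w$ but one are fixed, then $vw$ is an injective function of the remaining letter.*

### 2.1 Growing one half of the path

Let $P_0$ be a rainbow path with at most three edges, ending at $v_0$. Let $C$ be the set of colours not on $P_0$. Let $A$ contain each vertex $y\notin P_0$ independently with probability $\alpha(y)$. Independently, let $X$ be a uniformly random $m$-subset of $C$, where $|m-d/2|\le2$.

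An *extension* is a rainbow path starting at $v_0$, with its colours in $X$ and its other vertices in $A$.

**Lemma 5.** *There is an absolute constant $\delta>0$ such that the following holds for every fixed $0<\kappa<1/100$ and all large $d$. Assume one of these hypotheses.*

**(H1)** *$B=20$ and $\alpha\ge1/20$. There is a set $W\ni v_0$ on which $\alpha\ge9/10$, and every vertex of $W$ has at least $(1-\delta)d$ out-neighbours in $W$.*

**(H2)** *$B=20/\kappa$, $\alpha\equiv1/2-\kappa/20$ and $W=V$. Every set of $d$ vertices spans fewer than $(1-5\kappa)d^2$ edges.*

*Put $\varphi=1/(100B^2)$. Then an extension with $m-1$ edges exists with probability at least $1-11\varphi$, and one with $m$ edges exists with probability at least $1/(3B)$.*

*Proof.* Choose constants
$$\delta\ll1/L\ll\psi\ll\theta\ll1/\ell\ll\varphi,$$
each small enough in terms of those to its right. Under (H1) they are absolute. Under (H2), read $\delta=0$ in the estimates below.

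**The process.** Draw colours from $C$ uniformly without replacement, and let $X$ consist of the first $m$. Before round $i=0,1,\dots$ we have:

- an extension ending at $v_i$;
- the set $U_i$ of undrawn colours, with $|U_i|\ge d/2-5$;
- a list of *waiting* colours, which are drawn but unused;
- weights $b_i:V\to[0,\infty)$, vanishing outside $A$ and on the current path.

Initially $b_0(y)=\mathbf 1_{y\in A}/\alpha(y)$.

Given a starting vertex $v$, colours $c_1,\dots,c_k$ with $k<r$, and a tuple $z=(z_1,\dots,z_r)$ of distinct colours, form the word
$$z_1c_1z_2c_2\cdots z_kc_k\,z_{k+1}\cdots z_{r-1}.\tag{1}$$
The letter $z_r$ is omitted. Let $T(z)$ be the set of vertices $vw$, where $w$ runs over the nonempty prefixes of (1). Call $z$ *admissible* if these vertices are distinct and, when $r=L$, lie in $W$.

In round $i$ take $v=v_i$. Put $\omega(z)=\prod_{u\in T(z)}b_i(u)$ if $z$ is admissible, and $\omega(z)=0$ otherwise. Draw a set of $r$ colours, and let $S$ be the mean of $\omega$ over its $r!$ orderings. A *successful* round chooses an ordering $z$ with $\omega(z)>0$, extends the path by (1), and makes $z_r$ wait. A *failed* round makes all $r$ new colours wait.

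*Phase 1* has $r=L$ and $k=0$. A round succeeds if $S\ge1-\psi$, and then chooses $z$ with probability proportional to $\omega(z)$. Let $h_i(y)$ be the probability, given $A$ and the past, that round $i$ adds $y$ to the path. Added vertices get weight zero, and all others get
$$b_{i+1}(y)=b_i(y)/(1-h_i(y)).$$

*Phase 2* consists of the last $t=\lfloor\theta d\rfloor$ rounds and has $r=\ell$. For $c_1,\dots,c_k$ we take as many waiting colours as possible, up to $\ell-1$. A round succeeds if $S>0$. Added vertices get weight zero, and other weights do not change.

So that exactly $m$ colours are drawn, we begin by drawing fewer than $L$ colours and letting them wait.

**Tests.** Distances are measured in the underlying undirected graph. A *test at $y$* has a length $r\le L$. It assigns to each $r$-tuple $z$ of distinct colours a number $f(z)\ge0$ and a set $R(z)$ of at most $2L$ vertices within distance $2L$ of $y$. We require, for every colour $c$ and vertex $u$, that
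$$\sum_{z\ni c}f(z)=O(d^{r-1}),\qquad\sum_{z:\,u\in R(z)}f(z)=O(d^{r-1}).\tag{2}$$

The *value* $\Phi_i$ of the test is the mean of $f(z)\prod_{u\in R(z)}b_i(u)$ over tuples from $U_i$. The test becomes *active* at the first time $s(y)$ at which $v_{s(y)}$ is within distance $3L$ of $y$. Its *target* is the mean of $f(z)$ over tuples from $U_{s(y)}$.

We use the following $d^{O(1)}$ tests at each $y$.

**(T1)** Take $r\in\{\ell,L\}$, any $c_1,\dots,c_k$, and starting vertex $y$. One test has $f(z)=\mathbf 1_{z\text{ admissible}}$ and $R=T$. For each permutation $\pi$ of the coordinates, another has
$$f(z)=B^{|T(z)\cap T(\pi z)|},\qquad R(z)=T(z)\cup T(\pi z).$$
For $r=\ell$ we also use these tests with $z_r$ appended to (1).

**(T2)** Take $r=L$, $k=0$, a starting vertex $v$ within distance $L$ of $y$, and $2\le j<L$. Put $f(z)=d\cdot\mathbf 1_{vz_1\cdots z_j=y}$ and $R(z)=T(z)\setminus\{y\}$.

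**(T3)** Take $r=L-1$, $f=1$ and $R(z)=\{yz_1\cdots z_j:1\le j\le L-2\}\setminus\{y\}$.

Condition (2) follows from $(*)$. In (T2), the equation $vz_1\cdots z_j=y$ together with one prescribed colour, or one other prescribed vertex, determines two letters from the rest. This uses $j\ge2$.

**Step 1: tests start near their targets.** A round only inspects or changes weights within distance $L$ of its starting vertex. Hence at time $s(y)$ the weights within distance $2L$ of $y$ are unchanged and uninspected. Given what the process has seen, they are independent, and have mean $1$ outside $P_0$. By (2), the conditional mean of $\Phi_{s(y)}$ is the target up to $O(1/d)$.

Changing the weight of $u$ changes $\Phi_{s(y)}$ by at most some $\Delta_u=O(1/d)$, where $\sum_u\Delta_u=O(1)$. By bounded differences, the error exceeds $d^{-2/5}$ with probability at most $\exp(-\Omega(d^{1/5}))$. Only $d^{O(1)}$ tests become active in each round. So with probability $1-o(1)$ every test, in either phase, starts within $d^{-2/5}$ of its target.

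Let $\tau$ be the first time, up to the end of Phase 1, at which an active test differs from its target by more than $d^{-1/3}$, or $\sqrt d$ consecutive rounds have failed. Put $\tau=\infty$ if there is no such time.

**Step 2: in Phase 1, $b_i\le B$ for $i\le\tau$.** Fix $y$. While its weight is positive,
$$1/b_{i+1}(y)=1/b_i(y)-h_i(y)/b_i(y).$$
It therefore suffices to show that $\sum_{i<\tau}h_i(y)/b_i(y)\le\alpha(y)-1/B$.

A term vanishes unless $v_i$ is within distance $L$ of $y$. For the other terms put $u=|U_{s(y)}|$, and let $p_j$ be the probability that $v_iz_1\cdots z_j=y$ for a random tuple from $U_{s(y)}$. Then $p_j\le1/(u-L)$.

Round $i$ chooses a given tuple $z$ with probability at most $\omega(z)/(1-\psi)$ times its uniform probability. Split according to the position $j$ of $y$, using (T3) for $j=1$ and (T2) for $j\ge2$. This gives
$$\frac{h_i(y)}{b_i(y)}\le\frac1{1-\psi}\Big(\frac3d+\sum_{j=2}^{L-1}p_j\Big).\tag{3}$$
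At most $(u-d/2+5)/L$ rounds of Phase 1 remain at time $s(y)$. Thus
$$\sum_{i<\tau}h_i(y)/b_i(y)\le1-\frac d{2u}+\psi\le\frac12+\psi.$$
This suffices under (H1), where $h_i=0$ outside $W$. It also suffices under (H2) if $u\le(1-\kappa)d$.

Suppose now that (H2) holds and $u>(1-\kappa)d$. We claim that $\min(p_j,p_{j+1})\le(1-\kappa)/u$ for $2\le j\le L-2$. Put $x_j=v_iz_1\cdots z_j$, and let $Q$ be the in-neighbourhood of $y$, which has $d$ vertices. We have $p_j\le\mathbb P(x_{j-1}\in Q)/(u-L)$. So if the claim fails,
$$\mathbb P(x_{j-1},x_j\in Q)\ge1-2\kappa-o(1).$$
The pair $(x_{j-1},x_j)$ equals any given edge with probability at most $(u-L)^{-2}$. Hence $Q$ spans at least $(1-5\kappa)d^2$ edges, contrary to (H2).

Inserting the claim in (3) bounds the sum by $1/2-\kappa/4+\psi$, as required.

**Step 3: rounds usually succeed.** Suppose that $b_i\le B$ and that the tests (T1) for the current round are within $\eta$ of their targets.

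By $(*)$, two prefixes involving different sets of the letters $z_j$ lead to the same vertex with probability $O(1/d)$. Two distinct prefixes of (1) involving the same set differ by one letter, so they lead to different vertices. In Phase 1 the walk leaves $W$ with probability at most $3L\delta$. Hence
$$\mathbb ES\ge1-3L\delta-\eta-o(1).$$

Let $N(\pi)$ count the $j\in[r-1]$ with $\pi([j])=[j]$. The same observation shows that $|T(z)\cap T(\pi z)|\le2N(\pi)$, except with probability $O(1/d)$. Since $\mathbb ES^2=\mathbb E_{\pi,z}\,\omega(z)\omega(\pi z)$, we get
$$\mathbb ES^2\le a_r+\eta+o(1),\qquad\text{where }a_r=\mathbb E_\pi B^{2N(\pi)}.$$

Expand $(1+(B^2-1))^{N(\pi)}$ and group terms by their largest index. This gives
$$a_r=1+(B^2-1)\sum_{j=1}^{r-1}a_j\binom rj^{-1}\le1+\frac{4B^2}r\max_{j<r}a_j.$$
So $(a_r)$ is bounded and $a_r\to1$. Moreover,
$$\mathbb E(S-1)^2\le a_r-1+6L\delta+3\eta+o(1).\tag{4}$$
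In particular, each round of Phase 1 before $\tau$ fails with conditional probability at most $\psi$.

**Step 4: $\tau=\infty$ with probability $1-o(1)$.** By Step 3, a run of $\sqrt d$ failures has probability $o(1)$.

Fix an active test and a round $i<\tau$ of Phase 1. View $\Phi_i$ as a sum of terms, one for each $z$, each of size $O(f(z)/d^r)$. Call the letters of $z$ and the vertices of $R(z)$ its *items*. An item is *hit* if it is drawn or added to the path.

A nonzero term vanishes if one of its items is hit. Otherwise it is multiplied by $1+q+O(d^{-2})$, where
$$q=rL/|U_i|+\sum_{u\in R(z)}h_i(u)=O(1/d).$$
This $q$ is exactly the sum of the probabilities that the individual items are hit.

Each tuple is chosen with probability $O(d^{-L})$. By $(*)$, two given items are both hit with probability $O(d^{-2})$, unless they are a colour $c$ and the vertex $v_ic$. By inclusion–exclusion, the expected relative change of the term is $O(d^{-2})$, or $O(1/d)$ if it has such an exceptional pair of items. For a given $z$ the exception concerns $O(1)$ vertices $v_i$, and hence $O(\sqrt d)$ rounds. The total drift of $\Phi_i$ is therefore $O(d^{-1/2})$.

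By (2), each increment of $\Phi_i$ is $O(1/d)$. Azuma's inequality bounds the remaining fluctuation by $d^{-2/5}$, except with probability $\exp(-\Omega(d^{1/5}))$. A union bound as in Step 1 completes this step.

**Step 5: the waiting list drains.** With probability $1-o(1)$, Phase 1 ends with at most $L+d/L+2\psi d\le t/2$ waiting colours.

A round of Phase 2 changes each test (T1) of length $\ell$ by at most $C_0/d$, where $C_0$ depends only on $\ell$ and $B$. Since $\theta\ll1/\ell$, these tests, once active, stay within $\varphi/10$ of their targets. By (4), each round of Phase 2 fails with conditional probability at most $\varphi$.

If $Y$ colours are waiting, put
$$J=\lceil\max(Y-1,0)/(\ell-2)\rceil,\qquad g=2^J-1.$$
Set $g=0$ permanently once one of the exceptional events above occurs; these have total probability $o(1)$. A success replaces $J$ by $\max(J-1,0)$, and a failure increases $J$ by at most $2$. So the next value of $g$ has conditional mean at most
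$$g/2+\varphi(4g+3)\le\tfrac23g+3\varphi.$$
Before the last round we therefore have
$$\mathbb Eg\le(2/3)^{t-1}2^{t/2}+9\varphi=9\varphi+o(1).$$

Thus, with probability at least $1-10\varphi$, the last round begins with $Y\le1$ and with no exceptional event. If it succeeds, exactly one colour of $X$ is unused. This proves the first assertion.

For the second, append $z_\ell$ to (1) in the last round. The overlap in Step 3 is now at most $2N(\pi)+1$. Hence $\mathbb P(S>0)\ge(\mathbb ES)^2/\mathbb ES^2\ge1/(2B)$, and $(1-10\varphi)/(2B)\ge1/(3B)$. ∎

### 2.2 Combining the halves

Take $\delta$ from Lemma 5, and choose $\kappa$ with $21\sqrt\kappa\le\min(\delta,\varepsilon,1/4)$. We choose $P_0$ and assign the other vertices independently to sets $A_1,A_2,A_0$, as follows.

*Case 1: every $d$ vertices span fewer than $(1-5\kappa)d^2$ edges.* Let $P_0$ be a single vertex. Use the probabilities $1/2-\kappa/20$, $1/2-\kappa/20$ and $\kappa/10$.

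*Case 2: some set $Q$ of $d$ vertices spans at least $(1-5\kappa)d^2$ edges.* At most $10\kappa d^2$ edges cross between $Q$ and its complement. So the set $E$ of vertices incident with at least $\sqrt\kappa d$ crossing edges has size at most $20\sqrt\kappa d$. The sets $Q\setminus E$ and $V\setminus(Q\cup E)$ are nonempty; call them $W_1$ and $W_2$. Each induces a digraph with in- and out-degrees at least $(1-\delta)d$.

Give each vertex an out-label $j$ such that it has at least $d/3$ out-neighbours in $W_j$, and similarly an in-label. Vertices of $W_j$ get both labels $j$. By connectivity, either some vertex has different labels, or some edge joins vertices with different labels. Extend this vertex or edge by one step at each end. We obtain a rainbow path $P_0$ with at most three edges which, after renaming, runs from $W_2$ to $W_1$. Use the probabilities $(0.9,0.05,0.05)$ on $W_1$ and $(0.05,0.9,0.05)$ elsewhere.

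In both cases let $X$ be a uniformly random $\lfloor|C|/2\rfloor$-subset of $C$. Lemma 5 applies to $(A_1,X)$ at the end of $P_0$. In the reversed digraph it applies to $(A_2,C\setminus X)$ at the start of $P_0$.

Since $1/(3B)>11\varphi$, there is an outcome in which the first side uses all its colours and the second uses all but one. No independence between the sides is needed. Together with $P_0$ they form a rainbow path with $d-1$ edges.

For an abelian Cayley digraph, let $P_0$ run from $u_0$ to $v_0$, and put
$$e_1=v_0+\sum_{c\in X}c,\qquad e_2=u_0-\sum_{c\in C\setminus X}c.$$
These vertices are independent of the partition, and by $(*)$ they avoid $P_0$ with probability $1-o(1)$. So both lie in $A_0$ with probability at least $(1-o(1))/B^2>22\varphi$.

Hence there is an outcome in which this happens and each side has an extension missing exactly one colour. The missing colours lead to $e_1$ and $e_2$. Adding them gives a rainbow path with $d$ edges, or a cycle if $e_1=e_2$. This proves Theorem 3. ∎

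## 3. A random matching that can be explored

An *$(n,\varepsilon)$-system* is a 3-partite 3-uniform hypergraph with parts of size $n$ and minimum degree at least $(1-\varepsilon)n$, in which any two elements lie in at most one edge. Write $\operatorname{pm}(H)$ for the number of perfect matchings of $H$. Write $H-g$ for the result of deleting the three elements of an edge $g$.

**Lemma 6.** *Every $(n,1/100)$-system has weights $a_u>0$ such that the numbers $x_e=\prod_{u\in e}a_u$ lie in $[1/(2n),2/n]$ and satisfy $\sum_{e\ni u}x_e=1$ for every $u$.*

*Proof.* Consider the vectors $(t_u)$ with $|t_u|\le1/20$ and mean zero on each part. Put
$$F_u=\frac1n\sum_{\{u,v,w\}\in H}e^{t_v+t_w}.$$
The pairs $vw$ in this sum form a matching between two parts. If we complete it to a perfect matching, the average of $e^{t_v+t_w}$ lies in $[1,1.01]$. Hence $F_u\in[0.98,1.01]$.

Map $(t_u)$ to $(-\log F_u)$, recentred to have mean zero on each part. This maps our compact convex set continuously to itself, so it has a fixed point. There $e^{t_u}F_u$ is constant on each part. The three constants agree because the parts have equal size. A common rescaling of the numbers $e^{t_u}$ gives the weights. ∎

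Fix such *balanced weights* for every system, and put
$$U(H)=e^{-2n}\Big/\prod_ua_u.$$
Suppose other positive weights $a'_u$ have edge products $x'_e$ with total $T$. By Jensen's inequality,
$$\sum_u\log(a'_u/a_u)=\sum_ex_e\log(x'_e/x_e)\le n\log(T/n).$$
Therefore
$$U(H)\le e^{-2n}(T/n)^n\Big/\prod_ua'_u.\tag{5}$$

**Lemma 7.** *Let $H$ be an $(n,1/100)$-system with $n$ large, and put $\gamma=n^{-1/30}$.*

(a) *$\operatorname{pm}(H)\le e^{O(\sqrt n)}U(H)$.*

(b) *If $H-g$ is an $(n-1,1/100)$-system, then $U(H-g)\le e^{4/n}x_gU(H)$.*

(c) *If $H$ is an $(n,10^{-3})$-system, we can delete $\lceil\gamma n\rceil$ elements from each part to obtain $H_1$ with $\operatorname{pm}(H_1)\ge e^{-O(\gamma n\log n)}U(H_1)$.*

*Proof.* (a) Let $M$ be a uniformly random perfect matching. Give the elements $u$ of one part independent uniform times in $[0,1]$, and reveal their edges $M_u$ in decreasing order of time. Let $Z_u$ be the total $x$-weight of the edges through $u$ that are disjoint from those already revealed.

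By Jensen's inequality, the conditional entropy of $M_u$ plus the conditional mean of $\log x_{M_u}$ is at most $\log Z_u$. Any edge through $u$ other than $M_u$ meets two further, distinct edges of $M$. So, given $M$ and the time $t$ of $u$, the mean of $Z_u$ is at most $t^2+2/n$. The chain rule and Jensen's inequality now give
$$\log\operatorname{pm}(H)+\sum_u\log a_u\le n\int_0^1\log(t^2+2/n)\,dt=-2n+O(\sqrt n).$$

(b) Apply (5) to $H-g$ with the weights of $H$. Here $T=n-3+2x_g$, and $(T/(n-1))^{n-1}\le e^{-2+2x_g}$.

(c) Build a matching in $m=n-\lceil\gamma n\rceil$ steps. At each step choose an edge disjoint from the earlier ones, with probability proportional to $x_e$.

Put $p_i=1-i/n$. Let $D_i(u)$ be the weight of the edges through $u$ whose other two elements are uncovered after $i$ steps, and let
$$\xi_i=\max_{j\le i,\;u}|D_j(u)/p_j^2-1|.$$
Stop if $\xi_i>\gamma$.

Before stopping, the available edges have total weight $(1\pm\xi_i)np_i^3$. An uncovered element is covered at the next step with probability $(1\pm3\xi_i)/(np_i)$. Two given elements are both covered with probability $O(1/(n^2p_i^3))$. It follows that $D_i(u)/p_i^2$ has increments $O(1/(n\gamma^2))$, and that its expected increment has absolute value at most
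$$\big(7\xi_i+O(1/(n\gamma^2))\big)/(np_i).$$

By Azuma's inequality, with probability at least $1/2$ we have throughout
$$\xi_i\le2n^{-1/3}+\sum_{j<i}7\xi_j/(np_j).$$
Since $\sum_{j<m}1/(np_j)\le\log(1/\gamma)$, induction gives $\xi_i\le2n^{-1/3}\gamma^{-7}<\gamma$. The process then completes all $m$ steps. Summing the probabilities of these runs yields
$$\sum_{|M|=m}\prod_{e\in M}x_e\ge\frac1{2\,m!}\prod_{i<m}(1-\gamma)np_i^3\ge e^{-2n-O(\gamma n\log n)}.$$

There are $e^{O(\gamma n\log n)}$ possible uncovered sets. Deleting a suitable one gives $H_1$ with
$$\operatorname{pm}(H_1)\prod_{u\in H_1}a_u\ge e^{-2n-O(\gamma n\log n)}.$$
Finally apply (5) to $H_1$ with the weights of $H$, for which $T\le m$. ∎

Let $M$ be a uniformly random perfect matching of $H_1$. A *query* names an element of $H_1$ that is not on a revealed edge, and reveals its edge of $M$.

In the *ideal model* there is no $M$. Instead, each answer is drawn using the balanced weights of $H_1$ minus the revealed edges. During the first $n/1000$ queries this hypergraph satisfies Lemma 6. So every possible answer has conditional probability between $1/(2n)$ and $3/n$.

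**Lemma 8.** *Consider a deterministic adaptive procedure making at most $n/1000$ queries. The probability of any set of transcripts is at most $e^{O(\gamma n\log n)}$ times its probability in the ideal model.*

*Proof.* A transcript $g_1,\dots,g_q$ has probability $\operatorname{pm}(H_1-g_1-\dots-g_q)/\operatorname{pm}(H_1)$. Apply Lemma 7(a) to the numerator and Lemma 7(c) to the denominator, and then apply Lemma 7(b) $q$ times. ∎

## 4. Augmenting the matching

**Proposition 9.** *Let $\varepsilon=10^{-4}$, fix $\zeta>0$, and let $n$ be large. Let $D$ be an $\varepsilon$-dense digraph on $n$ vertices, some of which are called ports. Suppose every vertex has at least $\zeta n$ out-neighbours and at least $\zeta n$ in-neighbours that are ports. Then $D$ has a spanning rainbow subdigraph whose components are one path and an even number of cycles, each containing a port.*

Give each vertex two copies, its *row* and its *column*. An edge $x\to y$ of colour $z$ becomes the triple consisting of row $x$, column $y$ and colour $z$. These triples form an $(n,\varepsilon)$-system $H$. Its matchings are the rainbow unions of disjoint paths and cycles in $D$.

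Take $H_1$ and $M$ as in Section 3, and put
$$\lambda=\lceil\log^2n\rceil,\qquad K_0=n^{0.97},\qquad K=n^{0.99}.$$

### 4.1 Holes and moves

A matching is *safe* if each of its cycles contains a port. A *strand* is a walk along $M$, with at least one edge, that starts and ends at ports and has no internal port. Given a matching $N$, a strand is *usable* if it has at most $\lambda$ edges and they all belong to $N$.

**(S)** *Suppose we delete edges of distinct usable strands from a safe matching, and add edges, each sharing its row or column with a deleted edge. If the result is a matching, it is safe.*

Indeed, a cycle through an added edge follows part of a strand, forwards or backwards, to a port.

A *hole* of a matching is a triple $(x,y,z)$ consisting of an uncovered row, column and colour. Its *column pivot* is the column $u$ for which $(x,u,z)$ is an edge of $H$, if there is one. Suppose $u$ is covered by a matching edge $g=(x',u,z')$. The *column move* replaces $g$ by $(x,u,z)$ and changes the hole to $(x',y,z')$.

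Row and colour pivots and moves are defined symmetrically. In each case the hole keeps its element of the pivot's type and takes its other two elements from $g$.

A *chain* is a sequence of successive moves from a hole such that:

- odd-numbered moves are column moves;
- even-numbered moves are row or colour moves;
- the deleted edges lie in distinct usable strands.

Chains satisfy (S). In particular, the edge added by a colour move shares its row with the edge deleted just before.

A hole is *lively* if the holes reached from it by chains of even length at most $\lambda$ have at least $K$ different column pivots.

We will show that $M$ can be chosen with the following properties. Here $N$ ranges over all safe matchings with $|M\setminus N|\le n^{0.969}$.

**(A)** $M$ has at most $2n^{0.968}$ cycles.

**(B)** If $|N|<n$, deleting a suitable edge of $N$ gives a matching with a lively hole.

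**(C)** If $N$ has a lively hole and $|N|\le n-3$, there is a safe matching $N'$ with a lively hole such that $|N'|=|N|+1$ and $|N\setminus N'|=O(\lambda)$.

**(D)** If $N$ has a lively hole and $|N|=n-2$, the conclusion of Proposition 9 holds.

These imply the proposition. Delete an edge from each cycle of $M$, apply (B), apply (C) repeatedly, and finish with (D). In total only $O(\lambda n^{0.968})$ edges of $M$ are deleted.

To prove (A), note that at most $n^{0.968}$ cycles are longer than $n^{0.032}$. Put $r=n^{0.967}$, and follow $M$ for at most $n^{0.032}$ steps from each of $r$ given vertices. In the ideal model these walks close into $r$ different cycles with probability at most $(3n^{0.032}/n)^r$. Multiplying by $\binom nr$ gives at most $e^{-r}$. By Lemma 8, (A) holds with probability $1-o(1)$.

### 4.2 Exploration

For (B)–(D) we describe procedures making $O(K\lambda^2)$ queries. The input consists of the set $M\setminus N$, at most three disjoint holes, and one bit.

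A procedure first reveals the alleged edges of $M\setminus N$. It checks that they belong to $M$, and that every element of the given holes lies on one of them or outside $H_1$. Whenever it discovers that its input is wrong, it stops; this does not count as failure. A strand is usable precisely when it has at most $\lambda$ edges and avoids the input set.

There are $\exp(O(n^{0.969}\log n))$ inputs. Call an event *very likely* if its complement has probability $\exp(-\Omega(K_0))$ in the ideal model. By Lemma 8 and a union bound, it suffices to show that each procedure, on each fixed input, is very likely not to fail. We work in the ideal model from now on.

Partition the elements into *objects*. The row and column of a non-port vertex form one object, and every other element forms an object by itself. An object, or an element of it, is *fresh* if the whole object lies in $H_1$ and avoids all revealed edges. There are always $O(K\lambda^2)$ non-fresh objects. Elements of our holes are never fresh.

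To *examine* a fresh element, query it and then follow $M$ forwards and backwards from the answer. In each direction, stop at a port, after $\lambda$ steps, or when the next query is not permitted. The examination is *clean* if it reveals a usable strand.

A usable strand is revealed in full as soon as any of its edges is revealed. Thus every clean examination finds a new strand. Also, for every non-fresh element, the procedure knows whether it lies on a usable strand.

With probability $1-o(1)$, the first answer of an examination meets only fresh objects. Given any such answer, the examination is clean with probability $1-o(1)$. Indeed, each further query reaches a port with probability at least $\zeta/3$, and a non-fresh object with probability $O(K\lambda^2/n)$.

A *successor map* for an element $u$ is an injective map $f$ with these properties:

- it is defined on all but at most $2\varepsilon n$ of the edges $g\ni u$;
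- its values are elements of one type;
- the object of $f(g)$ is disjoint from $g$ for all but $O(1)$ edges $g$.

If querying $u$ reveals $g$, we call $f(g)$ a *successor*. Our basic example is the following.

$(\dagger)$ *Let $o\ne u$ have the same type as $u$, and choose one of the other two types. Let $f(g)$ be the element forming an edge with $o$ and the element of $g$ of the chosen type.*

This map is injective, and undefined for at most $\varepsilon n$ edges. Its value is not in $g$, because $o\ne u$. Since $D$ has no loops, its value can share an object with an element of $g$ only if that element is $u$, which happens at most once. In particular, after a move, the pivots of the other two types are successors.

**Lemma 10.** *Let $K_0/4\le k\le20K$, and let $u_1,\dots,u_k$ lie in distinct fresh objects. Give each $u_i$ either one successor map, or two of which exactly one has colour values. Let $F$ be a set of $O(k)$ other fresh objects. Examine the $u_i$ in turn, skipping any that are no longer fresh. The following are very likely.*

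(a) *All but $\varepsilon k$ objects of $F$ remain fresh.*

(b) *After discarding at most $20\varepsilon k$ indices, every $u_i$ has a clean examination, and all their successors exist and lie in distinct objects outside $F$ that are fresh at the end.*

*Proof.* Mark $F$ and the objects of the $u_i$. Immediately after querying $u_i$, mark its successors if they all exist and are fresh and unmarked. With conditional probability at least $1-12\varepsilon-o(1)$, this happens and the examination is clean. So it is very likely to go wrong at most $13\varepsilon k$ times.

There are $O(\lambda k)$ queries. Each answer meets a marked object, through an element other than the queried one, with conditional probability $O(k/n)$. As $\lambda k/n=o(1)$, it is very likely that at most $\varepsilon k$ marked objects are met in this way. Apart from being examined, this is the only way a marked object can cease to be fresh. ∎

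We call one application of this lemma a *round*.

### 4.3 Growing search trees

A *state* consists of a *base* matching, $h\le3$ disjoint holes of it, and a chain of even length from each hole. Its *tips* are the column pivots at the ends of these chains. A *population* is a family of states whose tips all exist and lie in distinct fresh objects.

Each new move below uses the strand found by its own clean examination. Thus chains from different holes use different strands, and none uses a strand cut in forming the base.

**Lemma 11.** *From a population of at least $K_0/2$ states with empty chains, it is very likely that we can construct a population of $K$ states with a common base and common holes, whose chains have length $O(\log n)$. Once the base is known, we may prescribe for each hole the parity of the number of row and column moves in its chains.*

*Proof.* A *generation* consists of two rounds. First examine every tip, taking as successors the row and colour pivots after its column move. Then examine these successors, taking as successor the column pivot after the corresponding move.

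If there were $k$ states, all examinations are retained for at least $k-180\varepsilon k\ge0.95k$ of them. In such a state every chain has two continuations, and they have opposite parities. Pairing up the continuations gives the state two children. So a generation multiplies the population by at least $1.9$.

Grow the population to size $K$, discarding any excess. Then repeat the following: run two generations, group the states by their original ancestor, keep the largest half of the groups (rounded up), and trim to $K$ states. After $O(\log n)$ repetitions only one ancestor remains.

Finally run two more generations. In the last, give each retained state a single child, choosing the continuations with the prescribed parities. At least $K$ states remain. ∎

**Proof of (B).** Let $z$ be an uncovered colour. Examine $K_0$ fresh colours. An answer $g$ with row $x$ and column $y$ gives the base $N\setminus\{g\}$ and the hole $(x,y,z)$. Its column pivot is a successor by $(\dagger)$. Lemmas 10 and 11 show that one of these holes is lively. ∎

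**Proof of (C) and (D).** Put $h=3$ in (C) and $h=2$ in (D). The input contains the lively hole and $h-1$ further disjoint holes.

*Step 1: find fresh pivots.* For $j=0,1,\dots,\lambda$, list the pivots permitted for the next move after chains of length $j$ from the lively hole. If they meet at least $2K_0$ fresh objects, stop. Otherwise examine the fresh ones in turn, after which the chains of length $j+1$ are known.

If we never stop, all the listed pivots lie among $O(K_0\lambda^2)<K$ non-fresh elements. The hole is then not lively, so the input was wrong.

If we stop at an odd $j$, make one further round with column pivots as successors. In either case we obtain $K_0$ chains of even length whose column pivots lie in distinct fresh objects.

*Step 2: give the other holes fresh pivots.* Let $(x',y',z')$ be another input hole. For each of our chains, make the next column move, reaching a hole $(x,y,z)$. Exchange colours between the two holes, obtaining $(x,y,z')$ and $(x',y',z)$.

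The colour pivot of the first and the row pivot of the second are successors by $(\dagger)$. In a second round make these two moves, with the resulting column pivots as successors.

If $h=3$, repeat this with the first and third holes, keeping the pivots of the second hole in $F$. All added edges satisfy (S). Regard all moves made so far as part of the base. By Lemma 10 we have a population of at least $K_0/2$ states with $h$ holes. Apply Lemma 11.

*Step 3: make two trees meet.* For each of the $K$ chains $b$ from the first hole, let $y_b$ be the column of its final hole and let $u_b$ be its tip.

Examine the $K$ tips of the second hole, with $F$ consisting of the objects of the $u_b$. For an answer $g'$ of colour $t$, and a fixed $b$, consider:

- the row $x$ for which $(x,y_b,t)$ is an edge;
- the colour $z$ for which $(x,u_b,z)$ is an edge.

The first is a successor by $(\dagger)$. The second is also a successor, since $u_b\ne y_b$ implies $z\ne t$. If the examination of $g'$ is clean, call $(x,u_b,z)$ a *winning edge for $b$*.

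The examinations do not depend on $b$. So by Lemma 10 and a union bound, it is very likely that every $b$ has at least $K/2$ winning edges whose rows and colours lie in distinct fresh objects outside $F$. It is also very likely that all but $\varepsilon K$ of the $u_b$ are still fresh.

Now examine the fresh $u_b$ in turn. By Lemma 10, it is very likely that at least $K/2$ are examined, and that each has at least $K/4$ winning edges with fresh row and colour when its turn comes. Each such examination is clean and begins with a winning edge with conditional probability at least $K/(10n)$. As $K^2/n=n^{0.98}$, it is very likely that this happens for some $b$.

Starting from the common base, perform chain $b$ and the relevant chain from the second hole, each followed by its column move. The row $x$, column $y_b$ and colour $t$ are now uncovered. Add the edge $(x,y_b,t)$. The result $N'$ has $|N|+1$ edges, is safe by (S), and satisfies $|N\setminus N'|=O(\lambda)$.

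In (C), the strands used by the $K$ chains from the third hole are untouched. That hole is therefore lively in $N'$.

In (D), $N'$ has $n-1$ edges, so it consists of one path and some cycles. The path ends at the tail of $g'$. Following the strand of $g'$ backwards shows that the path contains a port.

It remains to control the parity in (D). Adding a virtual edge $x\to y$ for each of the two holes $(x,y,z)$ turns a matching with $n-2$ edges into a permutation of the vertices. Row and column moves change its sign. Colour moves and colour exchanges leave it unchanged. The final addition merely makes one virtual edge real.

The input bit records the initial sign. Using the prescribed parities in Lemma 11, we arrange that the final permutation has an odd number of cycles. One of these corresponds to the path. This proves (D), and hence Proposition 9. ∎

## 5. Proof of Theorem 4

We set aside a structure that can merge the cycles in Proposition 9. An *alternating* path or cycle is one whose edges point alternately forwards and backwards. Alternating paths begin with a forward edge.

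**Lemma 12.** *Let $n$ be large. A properly coloured digraph with at most $n$ vertices, at most $n$ colours and at least $n^2/20$ edges contains two vertex-disjoint, identically coloured, rainbow alternating cycles of length $4$ or $8$.*

*Proof.* A *double path* of length $k$ is an ordered pair of vertex-disjoint rainbow alternating paths with $k$ edges and the same colour sequence. It determines ordered pairs of vertices $p_0,\dots,p_k$. It suffices to find two double paths of length $2$, or two of length $4$, that have the same end pairs and share no other vertex and no colour.

With the end pairs fixed, a double path of length $2$ is determined by any one internal vertex or colour together with its position. So among any nine of them, two are as required. We may therefore assume that there are at most eight for any end pairs.

The bipartite graph of tails and heads has a subgraph of minimum degree at least $n/40$. Hence there are $\Omega(n^5)$ rainbow alternating paths of length $4$. Each meets at most $25$ paths with the same colour sequence. By Cauchy–Schwarz there are $\Omega(n^6)$ double paths of length $4$, so $\Omega(n^2)$ of them have the same end pairs.

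Only $O(n)$ of these contain any given internal vertex or colour. Indeed, by symmetry suppose it occurs in $p_1$, in $p_2$, or among the first two colours. There are then $O(n)$ choices for $(p_1,p_2)$ and at most eight continuations. Hence two of the double paths are as required. ∎

Let $D$ be $10^{-5}$-dense on $n$ vertices. Put $m=\lfloor\beta n\rfloor$, where $\beta>0$ is a small absolute constant. Put each colour in a set $C^*$ independently with probability $1/2$, and choose distinct random vertices $a_1,b_1,\dots,a_m,b_m$. With high probability:

1. Every vertex has at least $m/3$ edges to the $a_j$, and at least $m/3$ edges from the $b_j$, with colours in $C^*$.
2. From any vertex to any other there are at least $n^2/10$ rainbow three-edge paths avoiding $C^*$.

The first follows from Chernoff's inequality. For the second, there are at least $0.99n^2$ rainbow three-edge paths and each colour occurs in $O(n)$ of them, so bounded differences applies.

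Call the paths in (2) *connectors*. Each internal vertex also lies in only $O(n)$ connectors with given ends. We can therefore choose $O(m)$ connectors greedily, with new colours and new internal vertices.

Also by (2), at least $n^2/10$ edges avoid $C^*$. Apply Lemma 12 repeatedly to obtain $m$ pairs of cycles avoiding $C^*$ and all $a_j,b_j$, with different pairs sharing no vertex or colour.

**Switches.** A *switch* has two entries, two exits and two *settings*. Each setting consists of two disjoint paths, its *channels*, which run from the entries to the exits and cover the switch. The two settings pair entries with exits in opposite ways.

An alternating cycle of length $2t$ consists of two matchings $\{r_i\to s_i\}$ and $\{r_i\to s_{i+1}\}$, with indices modulo $t$. If $t=2$ it is already a switch. If $t=4$, add connectors $s_3\leadsto r_1$ and $s_4\leadsto r_2$. One setting is then
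$$r_3\to s_3\leadsto r_1\to s_1,\qquad r_4\to s_4\leadsto r_2\to s_2,$$
and the other is
$$r_3\to s_4\leadsto r_2\to s_3\leadsto r_1\to s_2,\qquad r_4\to s_1.$$

The $j$th pair of cycles thus gives switches $S_j$ and $S'_j$. Put them in opposite settings. Their union is then rainbow, and changing both settings preserves its set of colours.

Using further connectors, form the following disjoint paths, whose union is rainbow.

- For each $j$, a *port path* runs from $a_j$ through the second channel of $S_j$ to $b_j$.
- A *backbone* runs through the first channels of $S_1,\dots,S_m$, then the first channels of $S'_1,\dots,S'_m$, then the second channels of $S'_1,\dots,S'_m$.

The $S'_j$ lie in series along two parallel stretches of the backbone. Changing an even number of them therefore leaves that part of the backbone a single path with the same ends and vertices.

**Merging the cycles.** Contract each of these $m+1$ paths to a vertex having the in-edges of its first vertex and the out-edges of its last. Delete loops and all colours used by the paths. This removes equally many vertices and colours, namely $O(m)$. For small $\beta$ the resulting digraph is $10^{-4}$-dense.

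Declare the contracted port paths to be ports. By (1), Proposition 9 applies with $\zeta=\beta/4$. Undo the contractions, and close the resulting path with a virtual edge. We obtain an odd number of cycles covering $D$, each containing a port path.

In each cycle other than the one containing the backbone, select one port path. An even number of indices $j$ is selected. Changing $S_j$ for a selected $j$ merges its cycle with the backbone's cycle. After these changes there is a single cycle.

Now change the corresponding $S'_j$. This keeps a single cycle and restores the original colours, each used once. Deleting the virtual edge leaves a rainbow Hamilton path. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Theorem 1.** Pass to a weakly connected component and put $\varepsilon=10^{-6}$. If it has more than $(1+\varepsilon)d$ vertices, apply Theorem 3. Otherwise any $d$ of its vertices induce an $\varepsilon$-dense digraph. Theorem 4 gives a rainbow path through these $d$ vertices. ∎

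**Corollary 2(a).** Apply Theorem 1 to the Cayley digraph with edges $g\to gs$ of colour $s$. List the missing colour first, followed by the colours of the path in order. The partial products are a left translate of the vertices of the path, so they are distinct. ∎

**Corollary 2(b).** Let the elements generate $G$ and have sum $s$. We need a rainbow path or cycle with $d$ edges in their Cayley digraph. Theorem 3 provides one if $|G|>(1+10^{-6})d$. If $s=0$, the missing colour closes the path from Theorem 1 into a cycle.

In the remaining case choose $d+1$ vertices including $0$ and $s$. Replace these two by one vertex having the out-edges of $0$ and the in-edges of $s$, and delete any loop. The result is $10^{-5}$-dense on $d$ vertices. By Theorem 4 it has a rainbow Hamilton path, which misses one tail $x$, one head $y$ and one colour $z$.

The sum of all possible heads minus the sum of all possible tails is $s$, which is also the sum of all colours. On every edge, head minus tail equals colour. Hence $y-x=z$. Adding this edge and separating $0$ from $s$ gives a rainbow path from $0$ to $s$ with $d$ edges. ∎

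**Corollary 2(c).** Permute the columns so that one symbol fills the diagonal. For $i\ne j$, colour $i\to j$ by the entry in cell $(i,j)$. This is a Latin digraph of degree $n-1$. Theorem 1 gives a rainbow path with $n-2$ edges, which misses one vertex $w$. Its cells together with $(w,w)$ form the required partial transversal. ∎
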